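\documentclass[11pt,a4paper]{article}
\usepackage[margin=25mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype,enumitem,booktabs,array}
\usepackage[hidelinks]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\ch}{\operatorname{ch}'}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\one}{\mathbf 1}
\newcommand{\R}{\mathbb R}
\newcommand{\load}[1]{\lVert #1\rVert}
\newcommand{\stepname}[1]{\par\medskip\noindent\textbf{#1}\par\nopagebreak\smallskip}
\title{\bfseries Line graphs are nearly chromatic-choosable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The List Colouring Conjecture asserts that the list chromatic index $\ch(G)$ of a multigraph equals its chromatic index $\chi'(G)$. Kahn proved that the ratio of the two tends to $1$. We prove that every multigraph with $m$ edges satisfies
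$\ch(G)\le\chi'(G)+O(\chi'(G)^{1/3}\log^8m)$.
Once $\chi'(G)$ exceeds a fixed power of $\log m$, this error is smaller than the square-root error that Molloy and Reed obtained for simple graphs. We also prove that lists of exactly the conjectured size suffice to colour all edges outside $O(\log^{11}m)$ forests. Neither result restricts the edge multiplicities. The proofs combine a rounding lemma for the matching polytope, a recursive selection of disjoint matchings, and the Goldberg--Seymour theorem.
\end{abstract}

\section{Introduction}\label{sec:intro}
Multigraphs in this paper are finite and loopless, and $\log$ is to base $2$. Given a list $L(e)$ of colours for each edge $e$ of a multigraph $G$, an \emph{$L$-colouring} is a proper edge-colouring in which every edge takes a colour from its list. The \emph{list chromatic index} $\ch(G)$ is the least $k$ for which lists of size $k$ always admit an $L$-colouring. It is at least the chromatic index $\chi'(G)$, and the line graph of $G$ is \emph{chromatic-choosable} when the two are equal.

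Gravier and Maffray \cite{GM98} conjectured that every claw-free graph is chromatic-choosable. This was recently proved for elementary graphs by Narayanan, Vasudevan and Somasundaram \cite{NVS26}, and then for all claw-free perfect graphs by Mishra, Narayanan and Shankar \cite{MNS26}. Both proofs rest on Galvin's theorem \cite{Gal95} that $\ch=\chi'$ for bipartite multigraphs. Beyond perfect graphs, the central open case is the List Colouring Conjecture, that $\ch=\chi'$ for every multigraph. We prove two approximations to it.

\begin{theorem}\label{thm:main}
There is a constant $C$ such that every multigraph $G$ with $m\ge2$ edges satisfies
\[
\ch(G)\le\chi'(G)+C\,\chi'(G)^{1/3}\log^{8}m .
\]
\end{theorem}

\begin{theorem}\label{thm:forests}
There is a constant $C$ with the following property. Let $G$ be a multigraph with $m\ge2$ edges, and let $L$ give each edge at least $\chi'(G)$ colours. Then $G-X$ has an $L$-colouring for some edge set $X$ that is a union of at most $C\log^{11}m$ forests. In particular, at most $C|V(G)|\log^{11}m$ edges are left uncoloured.
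\end{theorem}

For simple graphs of maximum degree $\Delta$, Kahn \cite{Kahn96} showed that $\ch\le\Delta+o(\Delta)$. The error was reduced to $O(\Delta^{2/3}\sqrt{\log\Delta})$ by H\"aggkvist and Janssen \cite{HJ97}, and to $O(\Delta^{1/2}\log^4\Delta)$ by Molloy and Reed \cite{MR00}. Multigraphs are harder, because their chromatic index depends on dense odd sets of vertices as well as on degrees. For them, Borodin, Kostochka and Woodall \cite{BKW97} proved that $\ch\le3\Delta/2$, and Kahn \cite{Kahn00} proved that $\ch\le\chi'+o(\chi')$. Theorem~\ref{thm:main} holds for all multigraphs, and its error is of smaller order than that of Molloy and Reed as soon as $\chi'\ge\log^{48}m$.

The conjecture itself remains open. Moreover, our bounds depend on $m$ and the earlier ones do not, so our theorems give nothing new when $\chi'$ is at most a small power of $\log m$.

Several ideas come from earlier work. Steering a list colouring by points of the matching polytope is due to Kahn \cite{Kahn00}. Our Rounding Lemma belongs to the tradition of Beck and Fiala \cite{BF81} and Lovett and Meka \cite{LM15}. Partial colouring inside a combinatorial polytope was used by Bansal and Nagarajan \cite{BN15}, and spectral and regularised potentials by Reis and Rothvoss \cite{RR20} and Pesenti and Vladu \cite{PV23}. Cutting alternating paths before merging two matchings is a device of Chekuri, Vondr\'ak and Zenklusen \cite{CVZ11}, and our recursion has the shape of Matou\v sek's merge-and-halve construction \cite{Mat95}. Our contributions are a spectral bound on the rank of the odd-set constraints that can become tight, and a way of keeping the matchings of different colours disjoint throughout the recursion.

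\subsection{Overview of the proof}
Give each uncoloured edge the weight $1/f(e)$, where $f(e)$ is the current size of its list. We keep this vector inside the matching polytope, with a little room to spare. In one \emph{phase} we use up a set $A$ of colours that takes a fraction of order $1/\log m$ from every list. If each colour of $A$ could be given a fractional matching, the room to spare would grow. Our task is to replace the fractional matchings by disjoint matchings while disturbing each constraint of the polytope very little. Independent random choices would disturb a constraint by about $\sqrt{\chi'}$ edges, and would give many edges more than one colour.

We first ask for $N$ disjoint matchings in each colour, each counted with weight $1/N$. When $N$ is nearly as large as $\chi'$ and every list meets $A$ in only a few colours, the Goldberg--Seymour theorem supplies them. To pass from $2N$ to $N$, we split $A$ into two halves and solve the problem for the first half. We then solve it for the second half on the unused edges. Finally we pair up the matchings of each colour and keep one side of every alternating path or cycle. The edges that we discard become available again.

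The sides are chosen by the Rounding Lemma, whose error is about $\sqrt\ell$ when the paths have length $\ell$. Cutting the paths down to this length costs about $\chi'/\ell$ edges at a vertex, and balancing the two gives the cube root. For Theorem~\ref{thm:forests} we place the cuts adaptively and charge each cut edge to only one of its ends.

\subsection{Notation}
We write $\delta(v)$ for the set of edges at $v$, and $E(S)$ for the set of edges with both ends in $S$. The indicator vector of $F\subseteq E$ is $\one_F$, and $w(F)=\sum_{e\in F}w_e$. Products, quotients and inequalities of vectors are coordinatewise, and $|x|$ is the Euclidean length of a vector $x$. An \emph{odd set} is a set of vertices of odd size at least $3$.

Both theorems are trivial for bounded $m$. So we assume that $m$ is sufficiently large, and we put
\[
g=\log m,\qquad \theta=\frac1{64g},\qquad Q=g^4 .
\]
All constants in $O(\cdot)$ are absolute. Table~\ref{tab:notation} lists the other recurring symbols.

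\begin{table}[ht]
\centering\small
\begin{tabular}{@{}>{$}l<{$}p{108mm}@{}}
\toprule
\load{w} & the load of a nonnegative edge weighting (\S\ref{sec:loads})\\
T,\ \sigma(T) & a test and its slope (Definition~\ref{def:test})\\
(A,N,\rho) & a set of colours, the number of matchings per colour, and a bound on the outdegree of the abandoned edges (Definition~\ref{def:adm})\\
\lambda_A & the vector with entries $|L(e)\cap A|$\\
k & the approximate size of the lists in the current phase\\
z & a supply: the fractional matching offered to each colour (\S\ref{sec:selection})\\
\bottomrule
\end{tabular}
\caption{Recurring notation.}\label{tab:notation}
\end{table}

\section{Main tools}\label{sec:tools}
\subsection{Loads and tight sets}\label{sec:loads}
The \emph{load} of $w\in\R^E_{\ge0}$, written $\load w$, is the least $\tau\ge0$ such that
\begin{equation}\label{eq:load}
w(\delta(v))\le\tau\quad\text{for all vertices }v,\qquad
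w(E(S))\le\tau\,\frac{|S|-1}2\quad\text{for all odd sets }S.
\end{equation}
The load is monotone, subadditive and positively homogeneous. A matching has load at most $1$, so $\load{\one_E}\le\chi'(G)$. By Edmonds' theorem \cite{Edm65}, the vectors of load at most $1$ form the matching polytope. We use the following consequence of the Goldberg--Seymour conjecture, which is now a theorem.

\begin{theorem}[Chen--Jing--Zang \cite{CJZ25}]\label{thm:GS}
Every multigraph $G=(V,E)$ satisfies $\chi'(G)\le\load{\one_E}+1$.
\end{theorem}

Suppose that $\load w\le\tau$. A vertex or an odd set is \emph{tight} if its inequality in \eqref{eq:load} is an equality. Two sets \emph{cross} if they meet and neither contains the other, and a family is \emph{laminar} if no two members cross. A laminar family on $n$ points has at most $n$ members of size at least $2$. The next lemma is a standard uncrossing argument (compare \cite{ELP82}).

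\begin{lemma}\label{lem:laminar}
Let $w\ge0$ and $\load w\le\tau$. There is a laminar family $\mathcal L$ of tight odd sets with the following property. Suppose that $\xi\in\R^E$ vanishes wherever $w$ does, that $\xi(\delta(v))=0$ for every tight vertex $v$, and that $\xi(E(S))=0$ for every $S\in\mathcal L$. Then $w+h\xi\ge0$ and $\load{w+h\xi}\le\tau$ for all sufficiently small $|h|$.
\end{lemma}
\begin{proof}
Delete the edges of weight zero, and let $\mathcal L$ be a maximal laminar family of tight odd sets. Let $W$ be spanned by the vectors $\one_{E(S)}$ with $S\in\mathcal L$ and $\one_{\delta(v)}$ with $v$ tight. It suffices to show that $\one_{E(S')}\in W$ for every tight odd set $S'$. If not, take a counterexample $S'$ crossing the fewest members of $\mathcal L$. By maximality it crosses some $S\in\mathcal L$. We have
\[
\one_{E(S)}+\one_{E(S')}\le
\begin{cases}
\one_{E(S\cap S')}+\one_{E(S\cup S')}&\text{if $|S\cap S'|$ is odd},\\[2pt]
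\one_{E(S\setminus S')}+\one_{E(S'\setminus S)}+\sum_{v\in S\cap S'}\one_{\delta(v)}&\text{if $|S\cap S'|$ is even}.
\end{cases}
\]
In each case the two sets on the right have odd size, and singletons contribute nothing. The bounds in \eqref{eq:load} add up to $\tau(|S|+|S'|-2)/2$ on both sides. Hence all odd sets and vertices on the right are tight, and the two sides are equal because $w>0$.

A member of $\mathcal L$ that crosses one of the two new sets also crosses $S'$, while $S$ crosses neither of them. By the choice of $S'$, the right side lies in $W$. So does $\one_{E(S')}$, a contradiction.
\end{proof}

\subsection{Rounding inside the matching polytope}
\begin{definition}
An \emph{$\ell$-block system} on a multigraph $H$ is a partition of its edges into \emph{blocks}, each with at most $\ell$ edges in all and at most two edges at any vertex. Each block $B$ carries a probability distribution on a finite set of \emph{options}. These are vectors in $\R^B_{\ge0}$, any two of which differ by at most $1$ in every coordinate. The \emph{mean} of the system is the vector that equals the expected option on each block.
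\end{definition}

\begin{lemma}[Rounding Lemma]\label{lem:round}
Let $H$ have at most $m^2$ edges and be the vertex-disjoint union of multigraphs $H_1,H_2,\dots$. Take an $\ell$-block system on $H$ with mean $w$ and at most $2^r$ options per block. One can choose an option of positive probability in each block so that the resulting vector $w^*$ satisfies
\[
\load{w^*|_{H_i}}\le\load{w|_{H_i}}+O\bigl(r\sqrt\ell\,g^{3/2}\bigr)\qquad\text{for every }i.
\]
\end{lemma}
\begin{proof}
Discard the options of probability zero. It suffices to treat $r=1$. Indeed, we may divide the options of each block into two groups of size at most $2^{r-1}$, choose between the conditional means of the groups, and continue inside the chosen groups.

Let $w_B^0,w_B^1$ be the options of $B$, and put $\xi_B=w_B^1-w_B^0$, extended by zero outside $B$. For parameters $t_B\in[0,1]$, let $w(t)$ equal $w_B^0+t_B\xi_B$ on each block $B$. Call $B$ \emph{fractional} if $0<t_B<1$. Suppose that $t^0$ has $q\ge1$ fractional blocks. We change only their parameters, so that at most $q/2$ remain fractional and the load on each $H_i$ rises by at most
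\[
\Lambda=45\eta\sqrt\ell,\qquad\text{where }\eta=\sqrt{\ln(6m^2)} .
\]
Repeating this $O(g)$ times proves the lemma.

\stepname{A matrix that measures the error.}
Let $d(v)$ count the edges at $v$ that lie in the $q$ fractional blocks, and let $V'=\{v:d(v)>0\}$. Direct each such edge as $v\to u$ with $d(v)\ge d(u)$. For $\xi$ supported on these edges, define a $V'\times V'$ matrix $Y(\xi)$ and a diagonal matrix $D(\xi)$ by
\[
Y(\xi)_{vu}=\frac1{\sqrt{d(v)}}\sum_{e\colon v\to u}\xi_e,\qquad
D(\xi)_{vv}=\frac{\xi(\delta(v))}{\sqrt{d(v)}},
\]
and put
\[
M(\xi)=\begin{pmatrix}0&Y(\xi)\\Y(\xi)^{\mathsf T}&0\end{pmatrix}\oplus D(\xi).
\]
This is a symmetric matrix of order at most $6m^2$, depending linearly on $\xi$. A block has at most two edges at a vertex, so the Cauchy--Schwarz inequality gives, for every $x$,
\[
\sum_B|Y(\xi_B)^{\mathsf T}x|^2\le2\sum_{e\colon v\to u}\frac{x_v^2}{d(v)}\le2|x|^2,\qquad
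\sum_B|Y(\xi_B)x|^2\le2\sum_{e\colon v\to u}\frac{x_u^2}{d(v)}\le2|x|^2 .
\]
Here $B$ runs over the $q$ blocks, and the last step uses $d(v)\ge d(u)$. Likewise $\sum_BD(\xi_B)_{vv}^2\le2$. Therefore
\begin{equation}\label{eq:variance}
\sum_BM(\xi_B)^2\preceq2I .
\end{equation}

\stepname{An extremal choice.}
Let $\Omega$ be the compact set of $t\in[0,1]^q$ with $\load{w(t)|_{H_i}}\le\tau_i:=\load{w(t^0)|_{H_i}}+\Lambda$ for all $i$. Choose $t\in\Omega$ maximising
\[
\varphi(t)=|t-t^0|^2-\frac q{4\eta^2}\,\Phi(t),\qquad\text{where }\
\Phi(t)=\ln\tr\exp\bigl(\eta M(w(t)-w(t^0))\bigr),
\]
and put $\xi=w(t)-w(t^0)$. We have $\varphi(t)\ge\varphi(t^0)\ge-q/4$ and $|t-t^0|^2\le q$, so $\Phi(t)\le5\eta^2$. Thus every eigenvalue of $M(\xi)$ is at most $5\eta$, and so is the operator norm of $Y(\xi)$. Evaluate $Y(\xi)$ on the vectors $\sqrt d\,\one_S$ and $\one_S$, and read off the entries of $D(\xi)$. With $d(S)=\sum_{v\in S}d(v)$, this gives
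\begin{equation}\label{eq:spectral}
\xi(E(S))\le5\eta\sqrt{d(S)\,|S|},\qquad\xi(\delta(v))\le5\eta\sqrt{d(v)}
\end{equation}
for all vertex sets $S$ and vertices $v$.

\stepname{Few equations are needed.}
Apply Lemma~\ref{lem:laminar} to each $w(t)|_{H_i}$ with the bound $\tau_i$. A tight vertex has $\xi(\delta(v))\ge\Lambda$, so $d(v)\ge81\ell$ by \eqref{eq:spectral}. A tight odd set has $\xi(E(S))\ge\Lambda(|S|-1)/2\ge\Lambda|S|/3$, so $d(S)\ge9\ell|S|$.

Now $\sum_vd(v)\le2\ell q$, so there are at most $2q/81$ tight vertices. The maximal members of the laminar families are disjoint, so they cover at most $2q/9$ vertices, and the families have at most $2q/9$ members in all. Lemma~\ref{lem:laminar} therefore imposes fewer than $q/4$ equations. If $q'$ blocks are fractional at $t$, let $W\subseteq\R^q$ be the space of vectors $y$, supported on these blocks, for which $\sum_By_B\xi_B$ satisfies the equations. Then
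\[
\dim W\ge q'-q/4 .
\]
If $w(t)$ vanishes on an edge of a fractional block, then both options vanish there. So Lemma~\ref{lem:laminar} gives $t+hy\in\Omega$ for $y\in W$ and small $|h|$.

\stepname{Few directions remain.}
Put $P=\exp(\eta M(\xi))/\tr\exp(\eta M(\xi))$ and $M_y=\sum_By_BM(\xi_B)$. For symmetric matrices $Z_0,Z_1$, the Golden--Thompson inequality says that $\tr e^{Z_0+hZ_1}\le\tr(e^{Z_0}e^{hZ_1})$. The two sides agree to first order at $h=0$, so the second derivative of the left side there is at most $\tr(e^{Z_0}Z_1^2)$. Hence the second derivative of $\Phi$ at $t$ in the direction $y$ is at most $\eta^2\tr(PM_y^2)$. As $t$ maximises $\varphi$, every unit vector $y\in W$ satisfies
\[
2\le\frac q4\tr(PM_y^2).
\]
Sum this over an orthonormal basis of $W$. If the basis is extended to an orthonormal basis of $\R^q$, the matrices $M_y^2\succeq0$ sum to the left side of \eqref{eq:variance}. Thus $2\dim W\le q/2$, and so $q'\le q/2$.
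\end{proof}

\section{Main Results: Line graphs}\label{sec:main}
Throughout this section, $G=(V,E)$ has at most $m$ edges and $L$ is a list assignment on $E$.

\begin{definition}\label{def:test}
A \emph{test} is a map $T\colon[0,1]^E\to\R^E_{\ge0}$ of the form $T(x)=a-bx$, where $a\ge b\ge0$. Its \emph{slope} is $\sigma(T)=\max_eb_e$. Given a family of tests and $p\in[0,1]^E$, a set $F\subseteq E$ \emph{follows $p$ within $\Theta$} if
\[
\load{T(\one_F)}\le\load{T(p)}+\Theta\,\sigma(T)\qquad\text{for every test $T$ in the family.}
\]
\end{definition}

To apply the Rounding Lemma to a family of tests, we take a separate copy of $G$ for each test $T$ of positive slope, and weight it by $T(x)/\sigma(T)$. We call these the \emph{test copies}. An edge whose value $x_e$ is already fixed gives blocks of one edge with one option.

\begin{definition}\label{def:adm}
Let $A$ be a set of colours. A set $F\subseteq E$ is \emph{$(A,N,\rho)$-admissible} if it can be partitioned into possibly empty sets $F_{c,i}$ ($c\in A$, $1\le i\le N$) and $X$ such that:
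\begin{itemize}
\item each $F_{c,i}$ is a matching whose edges all have $c$ in their lists;
\item $X$ has an orientation with all outdegrees at most $\rho$.
\end{itemize}
The edges of $X$ are \emph{abandoned}. If $\rho=0$ there are none.
\end{definition}

In each result below, part (a) leads to Theorem~\ref{thm:main} and part (b) to Theorem~\ref{thm:forests}.

\subsection{Halving the number of matchings}
\begin{lemma}[Halving Lemma]\label{lem:halve}
Suppose that $1\le k\le2m$ and $\load{\one_E}\le2k$. Fix $R$ tests, where $1\le R\le g+1$, and let $U\subseteq E$ be $(A,2N,\rho)$-admissible.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\rho=0$, then some $(A,N,0)$-admissible $F\subseteq U$ follows $\frac12\one_U$ within $O(k^{1/3}g^3)$.
\item Some $(A,N,\rho/2+O(g^3))$-admissible $F\subseteq U$ follows $\frac12\one_U$ within $O(g^2)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Arrange the $2N$ matchings of each colour in $N$ pairs. The components of the union of a pair are paths and even cycles, which we call \emph{pieces}. Each piece has two \emph{sides}, its intersections with the two matchings. Choosing one side of every piece gives $N$ matchings in each colour. This remains true if we first remove some edges and take the resulting components as the pieces.

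(a) Put $\ell=\lceil k^{2/3}\rceil$. Divide each piece into segments of $\ell$ consecutive edges and a remainder of fewer than $\ell$ edges. Regard each segment as a block whose options are the indicator vectors of its edges, with equal probabilities, and give all other edges weight $0$. The mean is at most $\one_E/\ell$. So the Rounding Lemma gives a set $Y$, containing one edge of each segment, with
\[
\load{\one_Y}\le2k/\ell+O(\sqrt\ell\,g^{5/2})=O(k^{1/3}g^3).
\]
Remove $Y$. Every piece now has at most $3\ell$ edges, and every test satisfies
\[
T(\tfrac12\one_{U\setminus Y})\le T(\tfrac12\one_U)+\sigma(T)\one_Y .
\]
In the test copies, let all copies of a piece form one block, with two equally likely options given by its sides. These blocks have at most $3\ell R$ edges. The Rounding Lemma chooses sides whose union follows $\frac12\one_{U\setminus Y}$ within $O(\sqrt\ell\,g^2)$, which proves (a).

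(b) Give each piece a parameter $t\in[0,1]$, initially $\frac12$. Let $x_e=t$ on one side of the piece and $x_e=1-t$ on the other. Put $x_e=\frac12$ on the abandoned edges and $x_e=0$ outside $U$, so that initially $x=\frac12\one_U$. To \emph{free} an edge is to remove it from its piece and fix its current value. The resulting pieces inherit the parameter, so $x$ does not change. We make all parameters integral in rounds, without increasing any $\load{T(x)}$.

\stepname{One round.}
Let $d(v)$ count the edges at $v$ in pieces with $0<t<1$, and let $n'$ be the number of vertices with $d(v)>0$. Direct each such edge as $u\to v$ with $d(u)\le d(v)$, and give it the \emph{mass} $1/d(u)$. The edges leaving any vertex have total mass at most $1$.

Put $K=80R$, and free all edges of mass at least $1/K$. Divide each remaining fractional piece into segments of mass in $[1/K,2/K)$ and a remainder of mass less than $1/K$. The edges of any $j$ segments have at least $j/K$ distinct tails. By Hall's theorem we can choose one edge from each segment so that no vertex is the tail of more than $K$ chosen edges. Free these too. The edges freed in this round have outdegree at most $2K$, and every fractional piece now has mass less than $5/K$.

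Consider the polytope of values in $[0,1]$ for the parameters of these pieces under which no $\load{T(x)}$ exceeds its current value. Move to a vertex of this polytope. For each test, Lemma~\ref{lem:laminar} imposes at most $2n'$ nontrivial equations on a change of the parameters, since only the $n'$ vertices and the traces of the laminar family on them matter. Also, $T(x)_e=0$ with $0<x_e<1$ forces $a_e=b_e=0$. If more than $2Rn'$ parameters were still fractional, we could therefore move both ways along a line inside the polytope, which is impossible at a vertex.

So the fractional pieces now have total mass at most $10Rn'/K=n'/8$. The mass of an edge $uv$ is at least half of $1/d(u)+1/d(v)$. Hence the new degrees $d'$ satisfy
\[
\sum_{v\colon d(v)>0}\frac{d'(v)}{d(v)}\le\frac{n'}4,
\]
and $d'(v)\le d(v)/2$ for at least $n'/2$ of these vertices.

\stepname{The last step.}
The sum $\sum_{d(v)>0}(1+\log d(v))$ lies between $n'$ and $n'(g+1)$, where $n'\le2m$, and a round decreases it by at least $n'/2$. After $O(g^2)$ rounds all parameters are therefore integral. The freed edges have outdegree $O(Kg^2)=O(g^3)$.

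It remains to round the values of the freed and abandoned edges. Add to the test copies a separate star for each vertex $v$, made of copies of the abandoned edges leaving $v$ and weighted by $x$. The load of a star is its total weight, here at most $\rho/2$. For each freed or abandoned edge $e$, let its copies form a block, with options corresponding to the values $1$ and $0$ and probabilities $x_e$ and $1-x_e$. These blocks have at most $R+1$ edges, so the Rounding Lemma has error $O(g^2)$. Let $F$ be the set of all edges with final value $1$, and count its freed edges as abandoned. This proves (b).
\end{proof}

\subsection{Selecting disjoint matchings}\label{sec:selection}
Suppose that $g^{10}\le k\le2m$, and define the integer $J$ by $Q\le\theta k2^{-J}<2Q$. Then $0\le J\le g$. Write $\lambda_A(e)=|L(e)\cap A|$.

A \emph{$k$-tree} is a complete binary tree of depth $J$ whose nodes are sets of colours, in which each internal node is the disjoint union of its children, and
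\begin{equation}\label{eq:tree}
\lambda_A(e)\le2\theta k\,2^{-j}\qquad\text{for every edge $e$ and every node $A$ of depth $j$.}
\end{equation}
For $0\le j\le J$, a \emph{$j$-supply} is a vector $z\ge0$ with
\[
\load z\le1\qquad\text{and}\qquad z_e\le\frac4k\Bigl(1+\frac1{2g}\Bigr)^j\quad\text{for all }e.
\]
Its entries are at most $8/k$. So for a node $A$ of depth $j$, the entries of $2^j\lambda_Az$ are at most $16\theta=1/(4g)$.

\begin{lemma}[Selection Lemma]\label{lem:select}
Suppose that $\load{\one_E}\le2k$. Let $A$ be a node of depth $j$ in a $k$-tree, let $z$ be a $j$-supply, and fix $j+1$ tests. There is an $(A,2^j,\rho_j)$-admissible set $F$, contained in the support of $z$, that follows $p=2^j\lambda_Az$ within $\Theta_j$. Here we may take either
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\Theta_j=O(g^8+k^{1/3}g^4)$ and $\rho_j=0$; or
\item $\Theta_j=O(g^8)$ and $\rho_j=O(g^4)$.
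\end{enumerate}
\end{lemma}
\begin{proof}
Let $h$ be the error in the corresponding part of the Halving Lemma. We use downward induction on $j$, with
\[
\Theta_J=5Q^2,\qquad\Theta_j=(1+8\theta)\Theta_{j+1}+h .
\]
In (a) every $\rho_j$ is $0$. In (b) we take $\rho_J=0$ and $\rho_j=\rho_{j+1}+O(g^3)$. Since $J\le g$, these recursions give the stated bounds.

\stepname{The leaves.}
Let $j=J$ and $N=2^J$. Then $\lambda_A\le4Q$ and $N>\theta k/(2Q)\ge Q$. Give each edge $e$ the following choices: it joins a set $F_c$ with probability $(N-Q)z_e$ for each $c\in L(e)\cap A$, and otherwise joins no set. The probabilities of joining sum to at most $p_e\le1$. Put $F=\bigcup_cF_c$.

Take the test copies for $x=\one_F$. For each $c\in A$, add a separate copy of the subgraph of edges whose lists contain $c$, weighted by $\one_{F_c}$. Its mean has load at most $N-Q$. Let all copies of an edge form one block. The blocks have $O(Q)$ edges and $O(Q)$ options, so the Rounding Lemma has error $O(g^{7/2}\log g)\le Q-1$.

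We obtain disjoint sets $F_c$ in the support of $z$ with $\load{\one_{F_c}}\le N-1$. By Theorem~\ref{thm:GS}, each is a union of $N$ disjoint matchings. Moreover $F$ follows $p-Q\lambda_Az$ within $Q$. As $\load{Q\lambda_Az}\le4Q^2$, it follows $p$ within $5Q^2$.

\stepname{The first child.}
Let $j<J$, and let $A_1,A_2$ be the children of $A$. Put $\Theta=\Theta_{j+1}$ and $p_i=2^{j+1}\lambda_{A_i}z$. Then $p=\frac12(p_1+p_2)$, and the entries of $p_1$ and $p_2$ are at most $1/(4g)$. Define
\[
Z(x)=z\,\frac{1-x}{1-p_1},\qquad
T_1(x)=T\Bigl(\frac x2+\frac{p_2}2\cdot\frac{1-x}{1-p_1}\Bigr)\quad\text{for each given test $T$.}
\]
Thus $Z(x)$ is the supply that $x$ leaves for $A_2$, and $T_1$ anticipates its use. The map $Z$ is a test of slope at most $8/k$, because $(1-1/(4g))^{-1}\le1+1/(2g)$. Since $0\le p_2/(1-p_1)\le1$, each $T_1$ is a test of slope at most $\sigma(T)/2$. Also $Z(p_1)=z$ and $T_1(p_1)=T(p)$.

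Apply the induction hypothesis to $A_1$, the supply $z$ and these $j+2$ tests. We obtain $F_1$ such that $x=\one_{F_1}$ satisfies
\[
\load{T_1(x)}\le\load{T(p)}+\tfrac12\Theta\sigma(T),\qquad
\load{Z(x)}\le1+\alpha,\quad\text{where }\alpha=8\Theta/k .
\]

\stepname{The second child.}
The vector $z'=Z(x)/(1+\alpha)$ is a $(j+1)$-supply. It vanishes on $F_1$ and wherever $z$ does. Put $p'=2^{j+1}\lambda_{A_2}z'$. Then $\load{p'}\le2\theta k$ by \eqref{eq:tree}, and $T_1(x)=T(\frac12x+\frac12(1+\alpha)p')$. Consequently
\[
\load{T(\tfrac12x+\tfrac12p')}\le\load{T_1(x)}+\alpha\theta k\,\sigma(T)
\le\load{T(p)}+(\tfrac12+8\theta)\Theta\sigma(T).
\]
Apply the induction hypothesis to $A_2$, the supply $z'$, the zero test, and the tests $y\mapsto T(\frac12x+\frac12y)$, which have slope $\sigma(T)/2$. We obtain a set $F_2$ disjoint from $F_1$. The union $U=F_1\cup F_2$ is $(A,2^{j+1},2\rho_{j+1})$-admissible, and
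\[
\load{T(\tfrac12\one_U)}\le\load{T(p)}+(1+8\theta)\Theta\sigma(T).
\]
The Halving Lemma, applied to $U$ and the given tests, provides $F$.
\end{proof}

\subsection{The colouring}
We prove both theorems in the following form.

\begin{proposition}\label{prop:colour}
Suppose that all lists have size $k_0\le2m$, and that $\load{\one_E}\le k_0-s$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $s\ge k_0^{1/3}g^7+g^{11}$, then $G$ has an $L$-colouring.
\item If $s\ge g^{11}$, then $G-X$ has an $L$-colouring for some $X\subseteq E$ that can be oriented with outdegrees $O(g^6)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $k_i=(1-\theta)^ik_0$ and $\gamma=1/(8g)$. At most $g/\theta=64g^2$ indices $i\ge0$ satisfy $k_i\ge s$.

\stepname{Ordering the colours.}
Label the colours independently and uniformly from $(0,k_0]$. Let $L_i(e)$ consist of the colours of $L(e)$ with label at most $k_i$, and put $f_i(e)=|L_i(e)|$.

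For each $i$ with $k_i\ge s$, consider the intervals $(0,k_i]$ and $(0,k_{i+1}]$. Consider also $(k_{i+1},k_i]$ and the intervals obtained from it by repeated bisection, down to the depth $J$ defined by $k=k_i$. Altogether there are at most $m^2$ intervals, each of length at least $Q$. The number of labels of a list in an interval is binomial, and its mean is the length of the interval. By Chernoff's inequality, its relative error exceeds $\gamma$ with probability at most $2e^{-\gamma^2Q/3}=2e^{-g^2/192}<m^{-3}$. Fix labels for which this happens for no list and no interval.

Let $A_i$ be the set of colours with labels in $(k_{i+1},k_i]$. Whenever $k_i\ge s$, the set $A_i$ is the root of a $k_i$-tree, and
\begin{equation}\label{eq:lists}
\frac{k_i}2\le f_i\le2k_i,\qquad f_{i+1}\ge\frac{k_{i+1}}2,\qquad
\frac{\lambda_{A_i}}{f_{i+1}}\ge\beta:=\frac{(1-2\gamma)\theta}{1-\theta}.
\end{equation}

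\stepname{The invariant.}
Let $\Theta$ bound the errors $\Theta_0$ in the relevant part of the Selection Lemma, over all $k\le k_0$. The hypothesis on $s$ gives $g^2\Theta=O(s/g)$. Define
\[
s_0=s,\qquad s_{i+1}=(1-2\gamma\theta)s_i-2\Theta .
\]
For $i\le64g^2$ we have $s_i\ge(1-2\gamma g)s-128g^2\Theta\ge s/2$.

We construct multigraphs $G=G_0\supseteq G_1\supseteq\cdots$. The edges outside $G_i$ will be abandoned or properly coloured from their lists with colours in $A_0\cup\dots\cup A_{i-1}$, and we shall have
\begin{equation}\label{eq:invariant}
\load{1/f_i}\le1-s_i/k_i\qquad\text{on }G_i .
\end{equation}
This holds for $i=0$. We stop as soon as $s_i/k_i\ge\frac12$. Until then $k_i>2s_i\ge s$, so there are at most $64g^2$ phases.

\stepname{One phase.}
Suppose that $\varepsilon=s_i/k_i<\frac12$, and work in $G_i$ with $k=k_i$. By \eqref{eq:lists} and \eqref{eq:invariant}, we have $\load{\one_{E(G_i)}}\le2k$, and $z=1/((1-\varepsilon)f_i)$ is a $0$-supply. The test $T(x)=(1-x)/f_{i+1}$ has slope at most $2/k_{i+1}$. Put $p=\lambda_{A_i}z$. Since $f_i=f_{i+1}+\lambda_{A_i}$,
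\[
T(p)=\frac1{f_i}\Bigl(1-\frac\varepsilon{1-\varepsilon}\cdot\frac{\lambda_{A_i}}{f_{i+1}}\Bigr),
\qquad\text{so}\qquad
\load{T(p)}\le1-\varepsilon(1+\beta)=1-\frac{(1-2\gamma\theta)s_i}{k_{i+1}} .
\]
The Selection Lemma gives an $(A_i,1,\rho_0)$-admissible set $F$ with $\load{T(\one_F)}\le1-s_{i+1}/k_{i+1}$. Give each matching $F_{c,1}$ the colour $c$, abandon the rest of $F$, and put $G_{i+1}=G_i-F$. The vector $T(\one_F)$ equals $1/f_{i+1}$ on $G_{i+1}$, so \eqref{eq:invariant} holds for $i+1$.

\stepname{Finishing greedily.}
When we stop, $\load{1/f_i}\le\frac12$ on $G_i$. Colour its edges from the lists $L_i$, in nondecreasing order of $f_i$. No colour in these lists was used in a phase. At each end of an edge $e$ there are at most $f_i(e)/2$ edges $e'$ with $f_i(e')\le f_i(e)$, counting $e$ itself. So fewer than $f_i(e)$ colours are forbidden when $e$ is reached, and the colouring can be completed.

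In (a), no edge was abandoned. In (b), the abandoned edges have outdegrees at most $64g^2\cdot O(g^4)=O(g^6)$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:main}}]
Write $\chi'=\chi'(G)$, and put $s=\lceil\chi'^{1/3}g^8\rceil$ and $k_0=\chi'+s$. If $\chi'\le g^{12}$, then $k_0\ge2\chi'\ge2\Delta(G)$, and lists of size $k_0$ can be coloured greedily. Otherwise $s\le\chi'$, so $k_0\le2\chi'\le2m$, and $s\ge k_0^{1/3}g^7+g^{11}$. Since $\load{\one_E}\le\chi'=k_0-s$, Proposition~\ref{prop:colour}(a) gives $\ch(G)\le k_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:forests}}]
Put $k_0=\chi'(G)$ and $s=\lceil g^{11}\rceil$, and shorten the lists to size $k_0$. If $k_0\le s$, take $X=E$. Otherwise delete $s$ colour classes of an optimal edge-colouring. What remains has load at most $k_0-s$. By Proposition~\ref{prop:colour}(b), it can be coloured apart from a set of edges with outdegrees $O(g^6)$.

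An edge set with outdegrees at most $1$ has at most one cycle in each component, so it is a union of two forests. The uncoloured edges are therefore covered by $s$ matchings and $O(g^6)$ further forests.
\end{proof}

\end{document}
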